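\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vrs}{\varrho^*}
\newcommand{\vu}{\mathbf u}
\newcommand{\vm}{\mathbf m}
\newcommand{\vf}{\mathbf f}
\newcommand{\vU}{\mathbf U}
\newcommand{\vV}{\mathbf V}
\newcommand{\vS}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Curl}{\operatorname{curl}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\T}{\mathcal T}
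\newcommand{\cB}{\mathcal B}

\title{Two-velocity compressible Navier--Stokes system\\ for mixtures with full viscosity matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Navier--Stokes system for a mixture of two compressible fluids, each moving with its own velocity, has a global weak solution for arbitrary symmetric positive definite matrices of shear and total viscosities. The flow takes place in a bounded domain of dimension $d=2,3$, the data are large and may contain vacuum, and the pressures grow with a common exponent $\gamma>d/2$. Earlier multidimensional results for the model with inertia required a triangular matrix of total viscosities. We also treat any number of fluids under a diagonal dominance condition. Compactness is obtained by dividing each density by a reference density, which is selected by a pointwise minimisation.
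\end{abstract}

\section{Introduction}

A classical description of a mixture lets all constituents occupy the same region, each with its own density and velocity, see Rajagopal and Tao \cite{RT}. The constituents interact through friction, and also through viscosity, since the stress in one of them responds to the rate of strain of the others. The viscosity coefficients are therefore matrices. This paper concerns the existence of global weak solutions when these matrices are full.

Let $\Omega\subset\R^d$, $d=2,3$, be a bounded domain and $Q_T=(0,T)\times\Omega$. For $i=1,\dots,N$ we consider
\begin{subequations}\label{main}
\begin{gather}
\pt\vr_i+\Div(\vr_i\vu_i)=0,\label{ce}\\
\pt(\vr_i\vu_i)+\Div(\vr_i\vu_i\otimes\vu_i)+\nabla p_i(\vr_i)-\Div\vS_i
=\sum_{j}\kappa_{ij}(\vu_j-\vu_i)+\vr_i\vf_i,\label{me}\\
\vS_i=\sum_{j}\Big(\mu_{ij}(\nabla\vu_j+\nabla^t\vu_j)+\lambda_{ij}\Div\vu_j\,\mathbb I\Big),
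\end{gather}
\end{subequations}
with the initial and boundary conditions
\begin{equation}\label{ibc}
\vr_i(0)=\vr_{0,i},\qquad \vr_i\vu_i(0)=\vm_{0,i},\qquad \vu_i|_{\partial\Omega}=0.
\end{equation}
The unknowns are the densities $\vr_i$ and the velocities $\vu_i$. The forces $\vf_i$ and the constants $\mu_{ij},\lambda_{ij},\kappa_{ij}$ are given, and the model pressure is $p_i(\vr)=a_i\vr^\gamma$. The matrix of total viscosities and its inverse are denoted by
\[
\nu=(\nu_{ij})=(2\mu_{ij}+\lambda_{ij}),\qquad A=\nu^{-1}.
\]

For $N=1$ global weak solutions were constructed by Lions \cite{L2} and, for $\gamma>3/2$ in dimension three, by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. The recent preprint \cite{HPZ} lowers the exponent to $\gamma>4/3$ on the torus, a direction that we do not pursue. The theory extends to several densities carried by one velocity \cite{M3,VWY,NP}. Much less is known when the velocities differ. Frehse, Goj and M\'alek \cite{FGM} and Frehse and Weigant \cite{FW} studied models without the inertial terms. The theorems of Kucher, Mamontov and Prokudin \cite{KMP,MP14} for steady flows keep the inertia but require $\nu$ to be triangular; see also \cite{MP13}. Mamontov and Prokudin \cite{MP18} reached full matrices for unsteady flows in a modified model, in which all constituents are carried by a common mean velocity and feel a common pressure. To our knowledge, global existence for \eqref{main} with a general symmetric matrix $\nu$ has remained open in dimensions two and three, even for $N=2$.

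The difficulty lies in the compactness of the densities. With bars denoting weak limits, the argument of Lions leads formally to
\[
\frac{d}{dt}\int_\Omega\big(\overline{\vr_i\log\vr_i}-\vr_i\log\vr_i\big)
=-\sum_jA_{ij}\int_\Omega\big(\overline{\vr_i\,p_j}-\vr_i\,\overline{p_j}\big).
\]
The terms with $j\ne i$ have no sign. For triangular $\nu$ they can be removed one at a time, but otherwise they form a loop. Nor are they controlled by the left-hand side, because $p_j'$ is unbounded. Anisotropic viscosity causes a related loss of sign, which was treated with transported weights by Bresch and Jabin \cite{BJ} and with the defect $\overline{\vr^\gamma}-\vr^\gamma$ by Bresch and Burtea \cite{BB}. Both devices follow a single flow, whereas here each defect travels along its own.

A quotient of densities resembling the one we use below appears in the paper of Pokorn\'y, Wr\'oblewska-Kami\'nska and Zatorska \cite{PWZ} on congested flows. Building on \cite{M3}, they divide the density by a second, transported density $\vrs$ and carry out the compactness argument on the quotient $Z=\vr/\vrs$. System \eqref{main} contains no second density, so we are free to introduce one. We measure the oscillations of $\vr_i$ by
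\begin{equation}\label{Jintro}
J_i=\min_{\vrs_i}\ \vrs_i\,\overline{h(Z_i)},\qquad Z_i=\frac{\vr_i}{\vrs_i},\qquad
Zh'(Z)-h(Z)=|Z^\gamma-1|^{1/\gamma}\operatorname{sgn}(Z-1),
\end{equation}
where the minimum is taken at each point of $Q_T$. Minimality takes the place of the transport equation for $\vrs$: it cancels the contribution of the limit divergence $\Div\vu_i$. The function $h$ is chosen so that the remaining terms depend only on the pressure fluctuations. They form the pairing of $A$ with the duality map of $\ell^{1+1/\gamma}$, and after a weighted sum over $i$ this pairing has a sign. No comparison of the different flows is needed.

Functionals that are homogeneous of degree one in two densities also appear in \cite{VWY,NP}, and the description of density oscillations by Young measures goes back to Serre \cite{Se}. The new points here are the choice of $h$ and the minimisation in \eqref{Jintro}.

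\section{Main result}

We first list the assumptions. The domain $\Omega$ is bounded and of class $C^{2+\alpha}$ for some $\alpha>0$, and
\begin{equation}\label{As1}
(\mu_{ij})\text{ and }\nu\text{ are positive definite},\qquad \kappa_{ij}=\kappa_{ji}\ge0,\qquad \vf_i\in L^\infty(Q_T;\R^d).
\end{equation}
Positive definiteness refers to the quadratic form; symmetry is assumed only where stated. For $\vu_j,\Theta\in W^{1,2}_0(\Omega;\R^d)$, integration by parts gives
\begin{equation}\label{curl}
\int_\Omega\vS_i:\nabla\Theta=\sum_j\int_\Omega\big(\mu_{ij}\Curl\vu_j\cdot\Curl\Theta+\nu_{ij}\Div\vu_j\,\Div\Theta\big).
\end{equation}
Hence the dissipation is coercive:
\begin{equation}\label{coer}
\mathcal D:=\sum_i\int_\Omega\vS_i:\nabla\vu_i+\frac12\sum_{i,j}\kappa_{ij}\int_\Omega|\vu_i-\vu_j|^2\ \ge\ \frac1C\sum_i\|\vu_i\|^2_{W^{1,2}(\Omega)}.
\end{equation}
The pressures satisfy
\begin{equation}\label{As2}
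p_i\in C^1[0,\infty),\quad p_i(0)=0,\quad p_i'\ge0,\quad \lim_{s\to\infty}\frac{p_i'(s)}{s^{\gamma-1}}=\gamma a_i>0,\quad \gamma>\frac d2 .
\end{equation}
In particular, on any bounded range of densities they may be unrelated monotone laws. For the initial data we suppose
\begin{equation}\label{As3}
0\le\vr_{0,i}\in L^\gamma(\Omega),\qquad \vm_{0,i}=\sqrt{\vr_{0,i}}\,\mathbf w_{0,i},\qquad \mathbf w_{0,i}\in L^2(\Omega;\R^d),
\end{equation}
with $\mathbf w_{0,i}=0$ where $\vr_{0,i}=0$. We put $H_i(s)=s\int_1^sp_i(z)z^{-2}\,dz$ and
\[
E=\sum_i\int_\Omega\Big(\frac12\vr_i|\vu_i|^2+H_i(\vr_i)\Big),\qquad
E_0=\sum_i\int_\Omega\Big(\frac12|\mathbf w_{0,i}|^2+H_i(\vr_{0,i})\Big).
\]

Let $\cB$ be the set of $b\in C^1[0,\infty)$ such that $b'$ has bounded support. We write $\T_if=\pt f+\Div(f\vu_i)$, and we say that $\T_if\le G$ \emph{with datum} $f_0$ if
\[
-\int_{Q_T}f(\pt\varphi+\vu_i\cdot\nabla\varphi)-\int_\Omega f_0\varphi(0)\le\int_{Q_T}G\varphi
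\quad\text{for all }0\le\varphi\in C^1_c([0,T)\times\overline\Omega).
\]
Equalities are understood in the same way.

\begin{Definition}\label{D}
The family $(\vr_i,\vu_i)_{i\le N}$ is a renormalized bounded energy weak solution of \eqref{main}, \eqref{ibc} if the following holds for every $i$.
\begin{enumerate}
\item We have $0\le\vr_i\in C_{\rm weak}([0,T];L^\gamma(\Omega))$, $\vu_i\in L^2(0,T;W^{1,2}_0(\Omega;\R^d))$ and $\vr_i\vu_i\in C_{\rm weak}([0,T];L^{2\gamma/(\gamma+1)}(\Omega;\R^d))$.
\item We have $\T_i\vr_i=0$ with datum $\vr_{0,i}$, and for all $b\in\cB$
\begin{equation}\label{ren}
\T_ib(\vr_i)=\big(b(\vr_i)-\vr_ib'(\vr_i)\big)\Div\vu_i\quad\text{with datum }b(\vr_{0,i}).
\end{equation}
\item Equation \eqref{me} holds in $\mathcal D'(Q_T)$, and $\vr_i\vu_i(0)=\vm_{0,i}$.
\item For a.a. $\tau\in(0,T)$,
\begin{equation}\label{ei}
E(\tau)+\int_0^\tau\mathcal D\,dt\le E_0+\sum_j\int_0^\tau\!\!\int_\Omega\vr_j\vf_j\cdot\vu_j .
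\end{equation}
\end{enumerate}
\end{Definition}

Our first theorem settles the case of two fluids.

\begin{Theorem}\label{T1}
Let $N=2$, $d=2,3$, $T>0$, and let $\nu$ be symmetric. Under the assumptions \eqref{As1}, \eqref{As2}, \eqref{As3}, problem \eqref{main}, \eqref{ibc} has a solution in the sense of Definition~\ref{D}.
\end{Theorem}

It is a particular case of a result for any number of fluids, in which we assume that
\begin{equation}\label{H}
\text{there are }x_1,\dots,x_N>0\text{ such that}\quad A_{ii}x_i>\sum_{j\ne i}|A_{ij}|x_j\quad\text{for all }i.
\end{equation}

\begin{Theorem}\label{T2}
Let $N\ge1$, $d=2,3$, $T>0$. Under the assumptions \eqref{As1}, \eqref{As2}, \eqref{As3} and \eqref{H}, problem \eqref{main}, \eqref{ibc} has a solution in the sense of Definition~\ref{D}.
\end{Theorem}

Indeed, for $N=2$ we have $\det\nu>0$, and \eqref{H} reads $\nu_{22}x_1>|\nu_{12}|x_2$, $\nu_{11}x_2>|\nu_{21}|x_1$. This can be achieved exactly when $|\nu_{12}\nu_{21}|<\nu_{11}\nu_{22}$. The last inequality follows from $\det\nu>0$ whenever $\nu_{12}\nu_{21}\ge0$, and in particular for symmetric $\nu$.

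\begin{Remark}
For every $N$, condition \eqref{H} holds if $\nu$ is triangular: take for $x_i$ a suitable geometric sequence. It also holds if $\nu_{ij}=d_i\delta_{ij}+k$ with $d_i>0$ and arbitrary $k\ge0$. In that case $A_{ij}\le0$ for $i\neq j$ and $\sum_jA_{ij}=d_i^{-1}(1+k\sum_ld_l^{-1})^{-1}>0$, so $x_i=1$ will do.
\end{Remark}

The proof also yields compactness of the set of all solutions.

\begin{Theorem}\label{T3}
Under the assumptions of Theorem~\ref{T2}, let $(\vr_{i,n},\vu_{i,n})$ be solutions whose data satisfy $\vr_{0,i,n}\to\vr_{0,i}$ in $L^\gamma(\Omega)$ and $\mathbf w_{0,i,n}\to\mathbf w_{0,i}$ in $L^2(\Omega)$. Then, for a subsequence, $\vr_{i,n}\to\vr_i$ strongly in $L^1(Q_T)$ and $\vu_{i,n}\rightharpoonup\vu_i$ in $L^2(0,T;W^{1,2}_0)$, and the limit is a solution with data $(\vr_{0,i},\vm_{0,i})$.
\end{Theorem}

\begin{Remark}
We do not treat pressures with different growth exponents at infinity, nor matrices that violate \eqref{H}. For $N\ge3$ the latter include some symmetric positive definite matrices.
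\end{Remark}

Section~\ref{S3} introduces an approximation with artificial diffusion $\ep$ and artificial pressure $\delta$. In Section~\ref{S4} we let $\ep\to0$; the main compactness statement is Proposition~\ref{P}. In Section~\ref{S5} we let $\delta\to0$ and finish the proofs of Theorems~\ref{T2} and~\ref{T3}.

\section{Approximate solution}\label{S3}

We abbreviate $L^a(0,T;L^b(\Omega))$ to $L^aL^b$. Since $\gamma>d/2$, we can fix $r>2$ and $q\in(1,2)$ with
\begin{equation}\label{exp}
\frac1\gamma+\frac2r<1,\qquad r<6\ \text{ if }d=3,\qquad \frac1q-\frac1d<\frac1r .
\end{equation}
Then $W^{1,2}(\Omega)\subset L^{r_1}(\Omega)$ for some $r_1>r$, and $W^{1,q}(\Omega)\subset L^r(\Omega)$. We also fix $\Gamma>\max\{6,\gamma\}$ so large that $\frac1\Gamma\le\min\{\frac1q-\frac12,\frac12-\frac1r\}$.

We use the scheme of \cite{FNP}. For $\ep,\delta>0$ put $p_i^\delta(s)=p_i(s)+\delta s^\Gamma$ and consider
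\begin{subequations}\label{app}
\begin{gather}
\pt\vr_i+\Div(\vr_i\vu_i)=\ep\Delta\vr_i,\qquad \nabla\vr_i\cdot\mathbf n|_{\partial\Omega}=0,\label{appc}\\
\pt(\vr_i\vu_i)+\Div(\vr_i\vu_i\otimes\vu_i)+\nabla p_i^\delta(\vr_i)+\ep(\nabla\vr_i\cdot\nabla)\vu_i-\Div\vS_i
=\sum_j\kappa_{ij}(\vu_j-\vu_i)+\vr_i\vf_i,\label{appm}
\end{gather}
\end{subequations}
with $\vu_i|_{\partial\Omega}=0$. The initial densities $\vr^\delta_{0,i}$ are smooth, positive and constant near $\partial\Omega$, and the initial momenta are $(\vr^\delta_{0,i})^{1/2}\mathbf w^\delta_{0,i}$ with $\mathbf w_{0,i}^\delta\in C_c^\infty(\Omega;\R^d)$. We choose them so that, as $\delta\to0$,
\begin{equation}\label{data}
\vr^\delta_{0,i}\to\vr_{0,i}\text{ in }L^\gamma(\Omega),\qquad
\delta\int_\Omega(\vr^\delta_{0,i})^\Gamma\to0,\qquad
\mathbf w^\delta_{0,i}\to\mathbf w_{0,i}\text{ in }L^2(\Omega).
\end{equation}
Let $E^\delta$ be the energy with $H_i$ replaced by $H^\delta_i(s)=H_i(s)+\delta s^\Gamma/(\Gamma-1)$.

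\begin{Proposition}\label{Papp}
Problem \eqref{app} has a solution with
\[
0\le\vr_i\in L^\infty L^\Gamma\cap L^2(0,T;W^{1,2}),\qquad \vu_i\in L^2(0,T;W^{1,2}_0),\qquad \pt\vr_i,\ \Delta\vr_i\in L^a(Q_T)
\]
for some $a>1$. Equation \eqref{appc} holds almost everywhere, \eqref{appm} holds in distributions, the initial data are attained, and \eqref{ei} holds for $E^\delta$. Moreover, $\ep\|\nabla\vr_i\|^2_{L^2(Q_T)}\le C$ with $C$ independent of $\ep$.
\end{Proposition}

\begin{proof}
For one fluid this is the result of \cite[Section~2]{FNP}; see also \cite[Chapter~7]{Fe} and \cite[Chapter~7]{NS}. The equations for different $i$ are coupled only by terms that are linear in the velocities, and these enter the construction as follows.

Seek every $\vu_i$ in the span of the first $k$ eigenfunctions of the Dirichlet Laplacian. The Neumann problem \eqref{appc} determines a positive $\vr_i$ from $\vu_i$ alone, so the mass operator is block diagonal and invertible. The coupling is a bounded linear map of the Galerkin space, and the contraction argument gives a local solution. Testing \eqref{appm} by $\vu_i$ and summing over $i$, we get
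\[
\frac d{dt}E^\delta+\mathcal D+\ep\sum_i\int_\Omega(H^\delta_i)''(\vr_i)|\nabla\vr_i|^2=\sum_i\int_\Omega\vr_i\vf_i\cdot\vu_i .
\]
By \eqref{coer} and the convexity of $H_i$, each pair $(\vr_i,\vu_i)$ obeys the same bounds as in the case of one fluid, and the solution is global. Testing \eqref{appc} by $\vr_i$ and using $\Gamma\ge4$ gives the bound for $\ep\|\nabla\vr_i\|^2_{L^2}$.

Every nonlinear term involves a single pair $(\vr_i,\vu_i)$. The limit $k\to\infty$ in these terms is taken for each $i$ separately as in \cite{FNP}, where the viscous stress enters only through its bound in $L^2(Q_T)$. The coupling terms converge weakly, and $\int\mathcal D\,dt$ is weakly lower semicontinuous.
\end{proof}

\section{Uniform estimates with respect to $\ep$ and limit $\ep\to0$}\label{S4}

In this section $\delta$ is fixed, and $(\vr_{i,n},\vu_{i,n})$ are the solutions of Proposition~\ref{Papp} for a sequence $\ep=\ep_n\to0$. We pass to subsequences without comment. To reuse the arguments in Section~\ref{S5}, we write $\theta=\Gamma$ and $P_i=p_i^\delta$.

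\subsection{Uniform estimates}\label{S41}

The energy inequality, conservation of mass and Gronwall's lemma give
\begin{equation}\label{bd}
\|\vr_{i,n}\|_{L^\infty L^\theta}+\big\|\vr_{i,n}|\vu_{i,n}|^2\big\|_{L^\infty L^1}+\|\vu_{i,n}\|_{L^2(0,T;W^{1,2})}+\sqrt\ep\,\|\nabla\vr_{i,n}\|_{L^2(Q_T)}\le C .
\end{equation}
In particular $\ep\nabla\vr_{i,n}\to0$ in $L^2(Q_T)$ and $\ep(\nabla\vr_{i,n}\cdot\nabla)\vu_{i,n}\to0$ in $L^1(Q_T)$. The equations and the Arzel\`a--Ascoli theorem then yield
\begin{equation}\label{conv}
\begin{aligned}
&\vu_{i,n}\rightharpoonup\vu_i\ \text{ in }L^2(0,T;W^{1,2}_0),&&\vr_{i,n}\to\vr_i\ \text{ in }C_{\rm weak}([0,T];L^\theta),\\
&\vr_{i,n}\vu_{i,n}\to\vr_i\vu_i\ \text{ in }C_{\rm weak}([0,T];L^{\frac{2\theta}{\theta+1}}),\quad&&
\vr_{i,n}\vu_{i,n}\otimes\vu_{i,n}\rightharpoonup\vr_i\vu_i\otimes\vu_i\ \text{ in }L^1(Q_T).
\end{aligned}
\end{equation}
The products are identified by the compact embedding $L^{2\theta/(\theta+1)}\subset W^{-1,2}$. By \eqref{exp}, the last one is bounded in $L^a(Q_T)$ for some $a>1$.

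The sequence $\big((\vr_{i,n})_i,(\Div\vu_{i,n})_i\big)$ generates a Young measure on $[0,\infty)^N\times\R^N$. We denote its variables by $(s,\xi)$ and integration against it at the point $(t,x)$ by $\av{\cdot}$. Variances and covariances refer to this measure. We have
\begin{equation}\label{YM}
\av{s_i}=\vr_i,\qquad \av{\xi_i}=\Div\vu_i,\qquad \int_{Q_T}\av{|s|^\theta+|\xi|^2}<\infty .
\end{equation}

\subsection{Limit in the continuity equations}

From \eqref{conv} we get $\T_i\vr_i=0$ with datum $\vr_i(0)=\vr_{0,i}^\delta$. For $b\in\cB\cap C^2$, equation \eqref{appc} gives, with indices omitted,
\[
\pt b(\vr)+\Div(b(\vr)\vu)=\big(b(\vr)-\vr b'(\vr)\big)\Div\vu+\ep\Delta b(\vr)-\ep b''(\vr)|\nabla\vr|^2 .
\]
Thus $\pt b(\vr_{i,n})$ is bounded in $L^1(0,T;W^{-1,1})$. As $\vu_{i,n}$ is bounded in $L^2(0,T;W^{1,2})$, we have $b(\vr_{i,n})\vu_{i,n}\rightharpoonup\av{b(s_i)}\vu_i$ by \cite[Lemma~5.1]{L2}. For convex $b$ it follows that
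\begin{equation}\label{sub}
\T_i\av{b(s_i)}\le\big\langle\big(b(s_i)-s_ib'(s_i)\big)\xi_i\big\rangle\quad\text{with datum }b(\vr_i(0)).
\end{equation}
By approximation in $C^1$, this holds for every convex $b\in\cB$.

We shall combine such inequalities by the following version of the DiPerna--Lions chain rule \cite{DL}. We omit the index $i$.

\begin{Lemma}\label{Lchain}
Let $\vu\in L^2(0,T;W^{1,2}_0)$ and let $f=(f_1,\dots,f_L)\in L^2(Q_T)$ satisfy $\T f_l\le G_l\in L^1(Q_T)$ with datum $f_0\in L^2(\Omega;\R^L)$.
\begin{enumerate}
\item[(a)] Let $\Phi\in C^1(\R^L)$ have bounded gradient. Suppose that, for each $l$, either $\T f_l=G_l$, or $\partial_l\Phi\ge0$ on a closed convex set containing $0$ and the values of $f$ and $f_0$. Then
\[
\T\Phi(f)\le\sum_l\partial_l\Phi(f)\,G_l+\big(\Phi(f)-f\cdot\nabla\Phi(f)\big)\Div\vu\quad\text{with datum }\Phi(f_0).
\]
Equality holds if $\T f_l=G_l$ for all $l$.
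\item[(b)] We have $\T\min_lf_l\le G$ with datum $\min_lf_{0,l}$, where $G(t,x)$ is the mean of $G_l(t,x)$ over the indices that attain the minimum at $(t,x)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Extend everything by zero outside $\Omega$, and set $f=f_0$, $\vu=0$, $G_l=0$ for $t<0$. After mollification in $x$ at scale $\ell$,
\[
\pt f_l^\ell\le K_l:=G_l^\ell-\vu\cdot\nabla f_l^\ell-f_l^\ell\Div\vu+R_l^\ell ,
\]
where $R^\ell_l\to0$ in $L^1_{\rm loc}$ by the commutator lemma \cite[Lemma~2.3]{L1}. Since $K_l\in L^1_{\rm loc}$, an auxiliary mollification in time shows that $\pt\Phi(f^\ell)\le\sum_l\partial_l\Phi(f^\ell)K_l$. Letting $\ell\to0$ proves (a).

For (b), apply (a) to $\Phi_k(f)=-k^{-1}\log\sum_le^{-kf_l}$. We have $|\Phi_k-f\cdot\nabla\Phi_k|\le k^{-1}\log L$. As $k\to\infty$, $\Phi_k$ tends uniformly to the minimum, and $\nabla\Phi_k(f)$ tends to the uniform distribution on the minimising indices.
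\end{proof}

\subsection{Uniform integrability of pressure}

Fix $\phi\in C_c^\infty(Q_T)$ and $0\le\zeta\in C_c^\infty(\Omega)$ with $\zeta=1$ near the support of $\phi$. For a scalar function $\beta$ set
\[
\Psi=\nabla\Delta^{-1}(\zeta\beta),\qquad \Theta=\phi\Psi,\qquad \Xi_j=\pt\Theta+(\vu_{j,n}\cdot\nabla)\Theta ,
\]
where $\Delta^{-1}$ is the inverse Laplacian on $\R^d$. The effective viscous fluxes are
\[
F_{j,n}=p_j^\delta(\vr_{j,n})-\sum_k\nu_{jk}\Div\vu_{k,n}.
\]
We have $\Div\Theta=\phi\beta+\nabla\phi\cdot\Psi$ and $\Curl\Theta=\nabla\phi\times\Psi$. Testing the $j$-th momentum equation by $\Theta$ and using \eqref{curl}, we find
\begin{equation}\label{test}
\Big|\int_{Q_T}\phi\,\beta F_{j,n}+\int_{Q_T}\vr_{j,n}\vu_{j,n}\cdot\Xi_j\Big|\le C\|\Psi\|_{L^\infty(\operatorname{supp}\phi)} .
\end{equation}
The constant depends only on $\phi$ and on the $L^1(Q_T)$ norms of the pressure, the velocity gradients and the terms without derivatives on $\Theta$. In every use of \eqref{test}, the function $\zeta\beta$ is first mollified in $x$ to make $\Theta$ admissible. The bounds do not depend on this mollification. When the pressure is being estimated, the mollification is removed by Fatou's lemma.

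Take $\beta=\vr_{j,n}$ and $\phi\ge0$. Then $\Psi$ is bounded and $\nabla\Theta$ is bounded in $L^\infty L^\Gamma$. The fields $\vr_{j,n}\vu_{j,n}$ and $\ep\nabla\vr_{j,n}$ are bounded in $L^2(Q_T)$, so by \eqref{appc} the same is true of $\Xi_j$. Hence
\begin{equation}\label{pr}
\vr_{j,n}\ \text{ is bounded in }L^{\Gamma+1}_{\rm loc}(Q_T),
\end{equation}
and $F_{j,n}$ is bounded in $L^{1+1/\Gamma}_{\rm loc}(Q_T)$.

\subsection{Effective viscous fluxes}

We need to pair the flux of one constituent with nonlinear functions of the density of another. Cross identities of this kind were used for steady flows in \cite{KMP,MP14}. The next lemma is a variant of the div--curl argument of \cite{L2,FNP}. It does not require the test function to be carried by $\vu_j$.

\begin{Lemma}\label{Lflux}
Let $\operatorname{supp}\zeta\subset\Omega'\Subset\Omega$. Suppose that $\beta_n\to0$ weakly-$*$ in $L^\infty((0,T)\times\Omega')$ and that $\pt\beta_n=\Div\vV_n+g_n$ there, with $\vV_n$ bounded in $L^2L^r$ and $g_n$ bounded in $L^2L^q$. Then $\int_{Q_T}\phi\,\beta_nF_{j,n}\to0$ for every $j$.
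\end{Lemma}

\begin{proof}
We omit the index $j$. By the Calder\'on--Zygmund estimates and \eqref{exp}, $\Psi_n$ is bounded in $L^\infty(0,T;W^{1,a}(\Omega))$ for every finite $a$, and $\pt\Psi_n$ is bounded in $L^2L^r$. So $\Psi_n$ is precompact in $C(\overline{Q_T})$, and it tends to zero uniformly. Also $\Xi_n$ is bounded in $L^2L^r$, whence
\[
\int_{Q_T}\vr_n|\Xi_n|^2\le C\|\vr_n\|_{L^\infty L^\gamma}\|\Xi_n\|^2_{L^2L^r}\le C .
\]
In view of \eqref{test}, it suffices to show that $\int\vr_n\vu_n\cdot\Xi_n\to0$.

Let $\vU\in C_c^\infty(Q_T;\R^d)$. Testing the continuity equation by $\vU\cdot\Theta_n$ gives
\[
\int_{Q_T}\vr_n\vU\cdot\Xi_n=-\int_{Q_T}\vr_n\big(\pt\vU+(\vu_n\cdot\nabla)\vU\big)\cdot\Theta_n+\ep\int_{Q_T}\nabla\vr_n\cdot\nabla(\vU\cdot\Theta_n)\ \to\ 0 .
\]
By the Cauchy--Schwarz inequality and \eqref{conv},
\[
\limsup_n\Big|\int_{Q_T}\vr_n(\vu_n-\vU)\cdot\Xi_n\Big|^2\le C\lim_n\int_{Q_T}\vr_n|\vu_n-\vU|^2=C\int_{Q_T}\vr|\vu-\vU|^2 .
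\]
The last integral is as small as we like if $\vU$ is close to $\vu$ in $L^2L^r$.
\end{proof}

Let $b\in\cB$. The lemma does not apply directly to $b(\vr_{i,n})$, because $\ep|\nabla\vr_{i,n}|^2$ is bounded only in $L^1$. We therefore fix $\eta>0$ and let $\tilde\vr_n$ be the spatial mollification of $\vr_{i,n}$ at scale $\eta\sqrt\ep$. On $(0,T)\times\Omega'$, the bound \eqref{bd} gives
\[
\|\tilde\vr_n-\vr_{i,n}\|_{L^2}\le C\eta,\qquad \|\ep\Delta\tilde\vr_n\|_{L^2}\le C/\eta .
\]
Moreover, $\pt\tilde\vr_n+\Div(\tilde\vr_n\vu_{i,n})=\ep\Delta\tilde\vr_n+R_n$, where the commutator $R_n$ is bounded in $L^2L^q$ by \cite[Lemma~2.3]{L1} and the choice of $\Gamma$. Thus
\[
\pt b(\tilde\vr_n)=-\Div\big(b(\tilde\vr_n)\vu_{i,n}\big)+\big(b(\tilde\vr_n)-\tilde\vr_nb'(\tilde\vr_n)\big)\Div\vu_{i,n}+b'(\tilde\vr_n)(\ep\Delta\tilde\vr_n+R_n).
\]
The weak limit of $b(\tilde\vr_n)$ satisfies an equation of the same form. So, for fixed $\eta$, Lemma~\ref{Lflux} applies to the difference $\beta_n$ between $b(\tilde\vr_n)$ and its weak limit.

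The function $\beta_n$ differs from $b(\vr_{i,n})-\av{b(s_i)}$ by at most $C\eta$ in $L^2$ and by at most $C$ in $L^\infty$. Since $F_{j,n}$ is bounded in $L^{1+1/\Gamma}_{\rm loc}$, we may let $\eta\to0$. As $\phi$ is arbitrary, we obtain for all $i,j$ and $b\in\cB$
\begin{equation}\label{evf}
\Cov\big(b(s_i),F_j\big)=0\quad\text{a.e. in }Q_T,\qquad\text{where }F_j=P_j(s_j)-\sum_k\nu_{jk}\xi_k .
\end{equation}

\subsection{Strong convergence of the densities}

For $\theta>1$ we write
\[
m=1+\frac1\theta,\qquad [y]=|y|^{1/\theta}\operatorname{sgn}y=|y|^{m-1}\operatorname{sgn}y .
\]
Condition \eqref{H} is used only through the following inequality, which rests on the classical diagonal scaling of $M$-matrices \cite{BP}.

\begin{Lemma}\label{Lmat}
Assume \eqref{H}, and let $\theta>1$ and $\alpha_1,\dots,\alpha_N>0$. There are $w_1,\dots,w_N>0$ and $c_0>0$ such that
\begin{equation}\label{accr}
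\sum_{i,j}w_iA_{ij}\alpha_j\,[y_i]\,y_j\ge c_0\sum_i|y_i|^m\qquad\text{for all }y\in\R^N .
\end{equation}
\end{Lemma}

\begin{proof}
Put $\hat A_{ii}=A_{ii}$ and $\hat A_{ij}=-|A_{ij}|$ for $i\ne j$. By \eqref{H}, the vector $\hat Ax$ has positive entries, and the Neumann series shows that $\hat A^{-1}$ exists and has nonnegative entries. So there is a vector $z$ with positive entries and $\sum_iz_i\hat A_{ij}=1$ for all $j$. Set $v_j=\alpha_jy_j/x_j$ and $w_i=z_i(\alpha_i/x_i)^{m-1}$. By Young's inequality, the left-hand side of \eqref{accr} is
\begin{align*}
\sum_{i,j}z_iA_{ij}x_j[v_i]v_j
&\ge\sum_{i,j}z_i\hat A_{ij}x_j\Big(\frac{m-1}m|v_i|^m+\frac1m|v_j|^m\Big)\\
&=\frac{m-1}m\sum_iz_i(\hat Ax)_i|v_i|^m+\frac1m\sum_jx_j|v_j|^m.\qedhere
\end{align*}
\end{proof}

\begin{Proposition}\label{P}
Assume \eqref{H}. Let $\theta>1$, and let $0\le P_i\in C^1[0,\infty)$ satisfy $P_i'(s)/s^{\theta-1}\to\theta\alpha_i>0$ as $s\to\infty$. Consider a Young measure satisfying \eqref{YM} with $\vu_i\in L^2(0,T;W^{1,2}_0)$. Suppose that, for all $i$ and $j$:
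\begin{enumerate}
\item[(i)] $\T_i\vr_i=0$ with a datum $0\le\vr_i(0)\in L^\theta(\Omega)$;
\item[(ii)] \eqref{sub} holds for all convex $b\in\cB$, and if $\theta<2$ it holds with equality for all $b\in\cB$;
\item[(iii)] \eqref{evf} holds for all $b\in\cB$.
\end{enumerate}
Then $\av{|s_i-\vr_i|}=0$ a.e. in $Q_T$ for every $i$.
\end{Proposition}

\begin{proof}
In Steps 2--5 the index $i$ is fixed and omitted.

\medskip\noindent\emph{Step 1. Second moments.}
The class $\cB$ is separable in the uniform norm, so the exceptional set in \eqref{evf} can be taken independent of $b$. Outside it, the signed measure $S\mapsto\av{1_S(s_i)(F_j-\av{F_j})}$ vanishes. Thus \eqref{evf} holds for all bounded Borel functions $b$.

Take $j=i$ and $b=\min\{P_i,k\}$. As $b$ is a nondecreasing $1$-Lipschitz function of $P_i$,
\[
\Var b\le\Cov(b,P_i)=\sum_l\nu_{il}\Cov(b,\xi_l)\le C(\Var b)^{1/2}\av{|\xi|^2}^{1/2}.
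\]
Letting $k\to\infty$ gives $\Var P_i(s_i)\le C\av{|\xi|^2}$. For $s,s'\ge0$ we have
\[
|s-s'|^\theta\le|s^\theta-s'^{\,\theta}|\le C\big(1+|P_i(s)-P_i(s')|\big).
\]
We write the variances as double integrals and use Jensen's inequality to obtain
\begin{equation}\label{V}
V_i:=\Var(s_i^\theta)\in L^1(Q_T),\qquad \av{|s_i-\vr_i|^{2\theta}}\le2V_i .
\end{equation}
In particular $F_j$ is square integrable for the Young measure, and \eqref{evf} extends to all square integrable $b(s_i)$. Since $\xi_i=\sum_jA_{ij}(P_j-F_j)$, at a.e. point we have
\begin{equation}\label{key}
\av{b(s_i)\,\xi_i}=\sum_jA_{ij}\av{b(s_i)P_j(s_j)}\qquad\text{whenever }\av{b(s_i)}=0,\ \av{b(s_i)^2}<\infty .
\end{equation}

\medskip\noindent\emph{Step 2. The limit $\vr$ satisfies \eqref{ren}.}
For $\theta\ge2$ this follows from (i) and Lemma~\ref{Lchain}(a). For $\theta<2$ we argue as Feireisl \cite{Fe01}. Let $T_k(s)=kT_1(s/k)$, where $T_1$ is smooth and concave, equals $s$ on $[0,1]$ and is constant on $[3,\infty)$. By (ii) and Lemma~\ref{Lchain}(a), the function $f_k=\av{T_k(s)}$ satisfies
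\[
\T b(f_k)=\big(b(f_k)-f_kb'(f_k)\big)\Div\vu+b'(f_k)\av{(T_k-sT_k')\xi},\qquad b\in\cB .
\]
Let $b'$ vanish outside $[0,M]$. We have $0\le T_k-sT_k'\le T_k1_{\{s>k\}}$, and $\av{T_k^2}\le M^2+\Var s$ where $f_k\le M$. So the last term is bounded by
\[
C(M^2+\Var s)^{1/2}\av{\xi^21_{\{s>k\}}}^{1/2},
\]
which tends to zero in $L^1(Q_T)$ by \eqref{V} and dominated convergence. As $f_k\to\vr$ a.e., \eqref{ren} follows.

\medskip\noindent\emph{Step 3. The reference density.}
Put $g(Z)=[Z^\theta-1]$ and define $h$ by
\[
h(1)=h'(1)=0,\qquad h''(Z)=\frac{g'(Z)}Z=Z^{\theta-2}|Z^\theta-1|^{\frac1\theta-1}.
\]
The right-hand side is integrable on bounded intervals. Hence $h\in C^1[0,\infty)$ is convex, $Zh'-h=g$ and $h(0)=1$. It behaves like a multiple of $|Z-1|^m$ near $1$ and like $Z\log Z$ at infinity, so
\begin{equation}\label{hb}
C^{-1}|Z-1|^m\max\{1,Z\}^{1-m}\le h(Z)\le C\big(|Z-1|+|Z-1|^\theta\big).
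\end{equation}
For $c>0$ let $b_c(s)=c\,h(s/c)$ and $B_c=\av{b_c(s)}$. Then
\[
sb_c'(s)-b_c(s)=[s^\theta-c^\theta],\qquad \partial_cB_c=-\av{g(s/c)} .
\]
Where $\vr>0$, the derivative $\partial_cB_c$ increases strictly from $-\infty$ to $1$. Thus $c\mapsto B_c$ is strictly convex and has a unique minimiser $\vrs>0$. Where $\vr=0$, we have $s=0$ almost surely and $B_c=c$, and we put $\vrs=0$. Define
\[
J=\inf_{c>0}B_c\ge0,\qquad Y=s^\theta-(\vrs)^\theta .
\]
We claim that
\begin{equation}\label{star}
\av{[Y]}=0,\qquad \vrs\le4\vr,\qquad \av{|Y|^m}\le V^{m/2},\qquad J\le C(1+V^{1/2}).
\end{equation}
All four are obvious where $\vr=0$. Elsewhere, the first is the equation $\partial_cB_c=0$ at $c=\vrs$. The second follows from it, because $g(Z)\le2Z-\frac12$. The first also says that $(\vrs)^\theta$ minimises $y\mapsto\av{|s^\theta-y|^m}$, and comparison with $y=\av{s^\theta}$ gives the third. For the fourth, use \eqref{hb} and \eqref{V} together with $J\le B_1$ if $\vr\le1$, and with $J\le B_\vr$ if $\vr>1$.

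It follows that $J\in L^2(Q_T)$. By Young's inequality, also $\av{|[Y]\xi|}\in L^1(Q_T)$.

\medskip\noindent\emph{Step 4. An inequality for fixed $c$.}
Let $\chi\in\cB$ have bounded support, with $0\le\chi\le1$ and $\chi=1$ near $0$. We claim that $\chi(\vr)B_c\in L^2(Q_T)$ and that
\begin{equation}\label{Wc}
\T\big(\chi(\vr)B_c\big)\le G_c:=-\chi(\vr)\av{[s^\theta-c^\theta]\,\xi}-\vr\chi'(\vr)B_c\Div\vu\ \in L^1(Q_T),
\end{equation}
with datum $(\chi b_c)(\vr(0))$. Where $\vr$ belongs to the support of $\chi$, both $\av{s^\theta}$ and $\av{s^2}^{1/2}$ are bounded by $C(1+V^{1/2})\in L^2(Q_T)$. Since $b_c(s)\le C_c(1+s^\theta)$ and $|[s^\theta-c^\theta]|\le s+c$, the integrability statements follow.

For $k>c$, let $b^k$ equal $b_c$ on $[0,k]$ and be affine with slope $\Lambda=b_c'(k)$ on $[k,\infty)$. Then $\tilde b(s)=b^k(s)-\Lambda s$ is a convex element of $\cB$, and (ii) gives
\[
\T\av{\tilde b(s)}\le-\av{[\min\{s,k\}^\theta-c^\theta]\,\xi}.
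\]
By Step 2,
\[
\T\chi(\vr)=\big(\chi(\vr)-\vr\chi'(\vr)\big)\Div\vu,\qquad \T\big(\vr\chi(\vr)\big)=-\vr^2\chi'(\vr)\Div\vu .
\]
Apply Lemma~\ref{Lchain}(a) to the product of the bounded functions $\chi(\vr)\ge0$ and $\av{\tilde b(s)}$, and add $\Lambda$ times the last equation. The result is
\[
\T\big(\chi(\vr)\av{b^k(s)}\big)\le-\chi(\vr)\av{[\min\{s,k\}^\theta-c^\theta]\,\xi}-\vr\chi'(\vr)\av{b^k(s)}\Div\vu .
\]
As $0\le b^k\le b_c$, dominated convergence for $k\to\infty$ yields \eqref{Wc}.

\medskip\noindent\emph{Step 5. Minimisation over $c$.}
Apply Lemma~\ref{Lchain}(b) to the functions $\chi(\vr)B_c$ with $c$ in the finite set $\mathcal C_K=\{l2^{-K}:1\le l\le K2^K\}$, and let $K\to\infty$.

Where $\chi(\vr)=0$ we also have $\chi'(\vr)=0$, so all $G_c$ vanish. Where $\chi(\vr)>0$, the function $\vrs$ is bounded by \eqref{star}. For large $K$, convexity then places every minimiser of $B_c$ over $\mathcal C_K$ within $2^{-K}$ of $\vrs$. The minimum is at most $B_1$ and decreases to $J$. The initial datum decreases to zero, since $\inf_cb_c(\vr(0))=0$. The bounds of Step 4 allow us to use dominated convergence, and we get
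\[
\T\big(\chi(\vr)J\big)\le-\chi(\vr)\av{[Y]\,\xi}-\vr\chi'(\vr)J\Div\vu\qquad\text{with datum }0 .
\]
Replace $\chi$ by $\chi(\cdot/R)$ and let $R\to\infty$. The last term tends to zero in $L^1(Q_T)$, because $J\Div\vu$ is integrable. We test with functions of time only and restore the index:
\begin{equation}\label{Ji}
\int_\Omega J_i(\tau)\le-\int_0^\tau\!\!\int_\Omega\av{[Y_i]\,\xi_i}\qquad\text{for a.a. }\tau\in(0,T).
\end{equation}

\medskip\noindent\emph{Step 6. Summation over the constituents.}
Write $P_j(s)=\alpha_js^\theta+\pi_j(s)$ and $\Pi_j=\pi_j(s_j)-\pi_j(\vrs_j)$. Since $\av{[Y_i]}=0$, we may apply \eqref{key} with $b(s_i)=[Y_i]$ and subtract $P_j(\vrs_j)$ from $P_j(s_j)$. This gives
\[
\av{[Y_i]\,\xi_i}=\sum_jA_{ij}\av{[Y_i](\alpha_jY_j+\Pi_j)} .
\]
By Lemma~\ref{Lmat} and Young's inequality,
\begin{equation}\label{sum}
\sum_iw_i\av{[Y_i]\,\xi_i}\ge\frac{c_0}2\sum_i\av{|Y_i|^m}-C\sum_j\av{|\Pi_j|^m}.
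\end{equation}

It remains to estimate $\Pi_j$, which vanishes where $\vr_j=0$. As $\pi_j'(s)=o(s^{\theta-1})$ at infinity, for every $\eta>0$ there are $M$ and $C_\eta$ such that
\[
|\pi_j(s)-\pi_j(c)|\le\eta\,|s^\theta-c^\theta|+C_\eta\big|\min\{s,M\}-\min\{c,M\}\big|.
\]
By \eqref{hb}, $b_c(s)\ge C^{-1}|s-c|^m\max\{s,c\}^{1-m}$. This implies
\[
\big|\min\{s,M\}-\min\{c,M\}\big|^m\le C_M\,b_c(s).
\]
Indeed, this is clear if $s,c\ge M$ or if $s,c\le2M$. In the remaining case $|s-c|\ge\frac12\max\{s,c\}\ge M$, so that $b_c(s)\ge M/C$. Taking $c=\vrs_j$, we find
\[
\av{|\Pi_j|^m}\le C\eta^m\av{|Y_j|^m}+C_\eta J_j .
\]
For small $\eta$, the right-hand side of \eqref{sum} is therefore at least $-C\sum_jJ_j$. Together with \eqref{Ji}, this yields
\[
\sum_iw_i\int_\Omega J_i(\tau)\le C\int_0^\tau\sum_iw_i\int_\Omega J_i\,dt .
\]
By Gronwall's lemma, $J_i=0$ a.e. Since $h$ vanishes only at $1$, we conclude that $s_i=\vrs_i=\vr_i$ almost surely.
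\end{proof}

\subsection{Momentum equations and energy inequality}\label{S46}

Proposition~\ref{P} applies with $\theta=\Gamma$, $P_i=p_i^\delta$ and $\alpha_i=\delta$. Thus $\vr_{i,n}\to\vr_i$ in measure, and hence in $L^1(Q_T)$. By \eqref{pr}, $p_i^\delta(\vr_{i,n})\to p_i^\delta(\vr_i)$ in $L^1_{\rm loc}(Q_T)$. With \eqref{conv}, this gives the momentum equations and their initial conditions. Equation \eqref{ren} was proved in Step 2.

We multiply the energy inequality by a nonnegative test function of $\tau$ and integrate. The kinetic energy and the work of the forces converge by \eqref{conv}. We use Fatou's lemma for $H_i^\delta$, which is bounded from below, and weak lower semicontinuity for the dissipation. This proves the following statement.

\begin{Proposition}\label{Pdelta}
For every $\delta>0$, problem \eqref{main}, \eqref{ibc} with the pressures $p_i^\delta$ and the data of Section~\ref{S3} has a solution in the sense of Definition~\ref{D}, with $\Gamma$ in place of $\gamma$ and $E^\delta$ in place of $E$.
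\end{Proposition}

\section{Passage to the limit $\delta\to0$}\label{S5}

Now let $(\vr_{i,n},\vu_{i,n})$ be the solutions of Proposition~\ref{Pdelta} for $\delta=\delta_n\to0$. To prove Theorem~\ref{T3} at the same time, we also allow them to be the solutions from that theorem, in which case $\delta_n=0$. In this section $\ep=0$, $\theta=\gamma$, $P_i=p_i$ and $\alpha_i=a_i$.

\subsection{Convergence following from the uniform estimates}

The initial energies converge to $E_0$, by \eqref{data} or by the assumptions of Theorem~\ref{T3}. So \eqref{bd} holds, and $\delta\vr_{i,n}^\Gamma$ is bounded in $L^\infty L^1$. As in Section~\ref{S41}, we obtain \eqref{conv}, a Young measure satisfying \eqref{YM}, and $\T_i\vr_i=0$ with datum $\vr_{0,i}$. Inequality \eqref{test} holds with a constant independent of $n$.

We use it with $\phi\ge0$ and $\beta=(1+\vr_{j,n})^\sigma$ for a small $\sigma>0$. By truncation, \eqref{ren} extends to this function. Thus $\pt\beta=-\Div(\beta\vu_{j,n})+g_n$ with $|g_n|\le\beta|\Div\vu_{j,n}|$, and $\beta$ is bounded in $L^\infty L^{\gamma/\sigma}$. If $\sigma$ is small enough, $\beta\vu_{j,n}$ is bounded in $L^2L^r$ and $g_n$ in $L^2L^q$. Then $\Psi$ is bounded in $L^\infty(Q_T)$, $\Xi_j$ is bounded in $L^2L^r$, and by \eqref{exp}
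\[
\Big|\int_{Q_T}\vr_{j,n}\vu_{j,n}\cdot\Xi_j\Big|\le C\|\vr_{j,n}\|_{L^\infty L^\gamma}\|\vu_{j,n}\|_{L^2L^r}\|\Xi_j\|_{L^2L^r}\le C .
\]
Consequently
\begin{equation}\label{pr2}
\vr_{j,n}^{\gamma+\sigma}+\delta\vr_{j,n}^{\Gamma+\sigma}\quad\text{is bounded in }L^1_{\rm loc}(Q_T).
\end{equation}
In particular, $\delta\vr_{j,n}^\Gamma\to0$ in $L^{1+\sigma/\Gamma}_{\rm loc}(Q_T)$, and $p_j(\vr_{j,n})$ is bounded in $L^{1+\sigma/\gamma}_{\rm loc}(Q_T)$.

\subsection{Strong convergence of the densities}

Let $b\in\cB$. By \eqref{ren}, $b(\vr_{i,n})$ converges in $C_{\rm weak}([0,T];L^2(\Omega))$, so that $b(\vr_{i,n})\vu_{i,n}\rightharpoonup\av{b(s_i)}\vu_i$. The initial densities converge strongly. Passing to the limit in \eqref{ren}, we obtain \eqref{sub} with equality.

The proof of Lemma~\ref{Lflux} used only \eqref{conv}, \eqref{test}, the bounds on the velocities, and the bound on the densities in $L^\infty L^\gamma$. So the lemma is still valid. By \eqref{ren} and its limit, it applies directly to $\beta_n=b(\vr_{i,n})-\av{b(s_i)}$. The artificial pressure disappears by \eqref{pr2}, and we obtain \eqref{evf} with $P_j=p_j$.

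All hypotheses of Proposition~\ref{P} are now verified with $\theta=\gamma$. Therefore $\vr_{i,n}\to\vr_i$ in $L^1(Q_T)$, and by \eqref{pr2}
\[
p_i(\vr_{i,n})+\delta\vr_{i,n}^\Gamma\to p_i(\vr_i)\quad\text{in }L^1_{\rm loc}(Q_T).
\]
The renormalized continuity equations, the momentum equations and the energy inequality follow as in Section~\ref{S46}. This proves Theorems~\ref{T2} and~\ref{T3}, and with them Theorem~\ref{T1}. \hfill$\Box$

\end{document}
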